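# Global nonlinear stability of expanding universes for the Einstein–Boltzmann system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove future global existence and nonlinear stability for the Einstein–Boltzmann system with Λ > 0, without symmetry assumptions. The cross sections allowed include Israel particles and hard spheres. Every expanding, spatially compact solution of Bianchi type is future stable under arbitrary small perturbations, however large its density and anisotropy. For type IX we assume Wald's condition against recollapse. The perturbed spacetimes are future causally geodesically complete and asymptotically de Sitter, and the gas freezes out to a limiting profile. Every closed oriented 3-manifold carries an open set of data with this behaviour. We also solve the local Cauchy problem for these cross sections.

## 1. Introduction

### 1.1 The system

The particles have unit mass, and $8\pi G=c=1$. By rescaling, which only multiplies the cross section by a constant, we take $\Lambda=3$.

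For $p\in\mathbb R^3$ put $p^0=\sqrt{1+|p|^2}$. We also write $p$ for the four-vector $(p^0,p)$, but $|p|$ always means the Euclidean norm of the spatial part. With $\eta$ the Minkowski product, set
$$r=r(p,q)=\eta(p-q,p-q)^{1/2},\qquad s=4+r^2 .$$
The post-collision momenta and the scattering angle are
$$p'=\tfrac12(p+q+r\omega),\qquad q'=\tfrac12(p+q-r\omega),\qquad \cos\theta=\eta(p-q,\omega)/r,$$
where $\omega$ runs over the sphere of unit four-vectors orthogonal to $p+q$. The collision operator is $Q=Q^+-Q^-$, where
$$Q^+(F,G)=\iint B\,F(p')G(q')\,d\omega\,dq,\qquad Q^-(F,G)=\iint B\,F(p)G(q)\,d\omega\,dq,$$
and $B=r\sqrt s\,\sigma(r,\theta)/(4p^0q^0)$. We assume only that $\sigma$ is measurable and
$$0\le\sigma(r,\theta)\le(1+r^{-1})\,\sigma_0(\theta),\qquad \int_0^\pi\sigma_0(\theta)\sin\theta\,d\theta<\infty. \tag{K}$$
This includes hard spheres ($\sigma$ constant) and Israel particles ($\sigma=\sigma_0(\theta)/(rs)$).

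The Einstein–Boltzmann system for a metric $\tilde g$ and a function $f$ on its mass shell is
$$\operatorname{Ric}(\tilde g)-3\tilde g=T-\tfrac12(\operatorname{tr}T)\tilde g,\qquad \mathcal Lf=p^0Q(f,f),\qquad T^{\mu\nu}=\int f\,p^\mu p^\nu\frac{dp}{p^0}.$$
Here $\mathcal L$ is the geodesic spray, and momenta are written in an orthonormal frame. Solutions and data are always smooth, with $f\ge0$ of Schwartz class in $p$, locally uniformly with all derivatives.

An *initial data set* $(\Sigma,h,k,f_0)$ is required to satisfy the constraints
$$R_h-|k|^2+(\operatorname{tr}k)^2=6+2\rho,\qquad \operatorname{div}k-d\operatorname{tr}k=T(n,\cdot).$$
Here $n$ is the future unit normal, $\rho=T(n,n)$, and $\operatorname{tr}k>0$ means expansion.

### 1.2 Previous results

Bancel and Choquet-Bruhat [3] proved local existence under strong hypotheses on the cross section. Lee and Rendall [12] emphasized the problem of extending this to physically motivated cross sections.

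To my knowledge, all previous global results for the coupled system assume spatial homogeneity.

- Noutchegueme, Takou and Dongo [13] obtained global existence for flat FLRW and locally rotationally symmetric Bianchi I data, under restrictions on the kernel.
- Lee and Nungesser obtained global existence and asymptotics for small distributions of Israel particles with Λ > 0, first in FLRW spacetimes [8] and then in Bianchi types other than IX [9].
- Further homogeneous small-data results cover soft potentials [10], as well as scalar fields and Bianchi I with Λ = 0 [11].

Spatially inhomogeneous global results in cosmology concern a prescribed metric. The most recent I know is that of Strain, Taylor and Velozo Ruiz [16], for massless particles on FLRW backgrounds.

Stability without symmetry for Λ > 0 is known in vacuum [7], for various fluids (see [14] and its references), and for collisionless matter [15]. The corresponding problem for the Boltzmann equation is posed at the end of [8]. We solve it here.

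### 1.3 Results

**Theorem 1 (Cauchy problem).** *Under (K), every initial data set has a maximal globally hyperbolic future development, unique up to isometry.*

For the other results, $\Sigma$ is closed and oriented. Fix a global frame $X_1,X_2,X_3$, with associated volume form $dx$. Sobolev norms of tensors are defined by applying products $X^I$ of these fields to their components. Applying Gram–Schmidt to the frame makes $f_0$ a function on $\Sigma\times\mathbb R^3$.

For $0<\tau\le1$ put
$$v=p/\tau,\qquad \langle v\rangle=\sqrt{1+|v|^2},\qquad L_i=p^0\partial_{v^i},\qquad R_{ij}=v^i\partial_{v^j}-v^j\partial_{v^i}.$$
Let $Z^I$ denote a product of $|I|$ of the fields $X_i,L_i,R_{ij}$, and define
$$\|F\|_{n,\ell;\tau}^2=\sum_{|I|\le n}\iint\langle v\rangle^{2\ell}|Z^IF|^2\,dv\,dx .$$
We omit $\tau$ when it is the current time. The distance between two data sets is
$$d=\|h-h'\|_{H^4}+\|k-k'\|_{H^3}+\|f_0-f_0'\|_{3,4;1}.$$

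**Theorem 2 (global existence and asymptotics).** *Let $\gamma$ be any smooth Riemannian metric on $\Sigma$. There are $\varepsilon_0,C>0$ with the following property. Suppose an initial data set satisfies, for some $\tau_0\in(0,1]$,*
$$\varepsilon:=\tau_0+\|\tau_0^2h-\gamma\|_{H^4}+\tau_0\|k-h\|_{H^3}+\tau_0^2M<\varepsilon_0,\qquad M:=\|f_0\|_{3,4;\tau_0}. \tag{1}$$
*Then its maximal future development is $(0,\tau_0]\times\Sigma$, with metric $\tilde g=\tau^{-2}g$ and $\tau$ decreasing to the future, and the following hold.*

*(a) The development is future causally geodesically complete.*

*(b) (Cosmic no-hair.) The metric $g$ has a Lipschitz extension to $\tau=0$. There it equals $-d\tau^2+\gamma_\infty$, with $\|\gamma_\infty-\gamma\|_{H^4}\le C\varepsilon$. Take coordinates centred at any point of $\Sigma$ and orthonormal there for $\gamma_\infty$. As $\lambda\to0$, the pullback of $\tilde g$ by $(\tau,x)\mapsto(\lambda\tau,\lambda x)$ equals the de Sitter metric $\tau^{-2}(-d\tau^2+dx^2)$ up to $O(\lambda)$ in $C^2_{\rm loc}(\{\tau>0\})$.*

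*(c) (Freeze-out.) Put $\|F\|_*=\|\langle v\rangle^3F\|_{H^2_xL^2_v}$. There is $f_\infty(x,v)\ge0$ with*
$$\|f(\tau)-f_\infty\|_*\le CM\sqrt{\tau_0\tau}.$$
*In an orthonormal frame adapted to the slices, $\tau^{-3}T^{\mu\nu}\to\delta^\mu_0\delta^\nu_0\int f_\infty\,dv$ uniformly on $\Sigma$.*

Call data on $\Sigma$ *of Bianchi type* if their lift to the universal cover is left invariant for some Lie group structure $G$ on that cover. Consider the condition

**(W)** There is $R_0\in[0,2\Lambda)$ such that every left-invariant metric on $G$ with the same volume form as $h$ has scalar curvature at most $R_0$.

This holds automatically, with $R_0=0$, unless $G=SU(2)$. For $SU(2)$, where recollapse can occur, it is Wald's condition [17].

**Theorem 3 (main theorem).** *Let an initial data set of Bianchi type satisfy $\operatorname{tr}k>0$ and (W). There is $\delta>0$ such that every initial data set within distance $\delta$ of it has a future causally geodesically complete maximal development. This development contains a Cauchy surface to which Theorem 2 applies, so it has the asymptotics (b) and (c).*

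No smallness is required of the background, and no symmetry of the perturbation. In particular, every expanding flat FLRW solution on $\mathbb T^3$ is stable. Even for unperturbed data, the theorem removes the smallness assumption of [8, 9] in the spatially compact case.

There are many perturbations satisfying the constraints. If $f_0\not\equiv0$ in Theorem 3, the matrix $\int f_0\,p^\mu p^\nu dp/p^0$ is positive definite. So for any small smooth perturbation of $(h,k)$, the constraints can be solved by $f_0'=f_0\,(1+c_\mu(x)p^\mu/p^0)$ with $c_\mu$ small.

**Corollary 4 (any topology, no thermalization).** *Let $\Sigma$ be any closed oriented 3-manifold, $\varphi(v)\ge0$ an even Schwartz function, and $\delta>0$. There is a nonempty open set of initial data on $\Sigma$ to which Theorem 2 applies and for which $\|f_\infty-\varphi\|_*<\delta$.*

Limits of Maxwellians are log-concave. Choosing $\varphi$ not log-concave therefore gives an open set of solutions whose limiting profile is not Maxwellian.

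Condition (K) excludes non-cutoff kernels, cross sections growing with $r$, and singularities stronger than $1/r$. We make no claim about those.

### 1.4 Method

Momenta concentrate at scale $\tau$, so the collision estimates must be uniform in this scale. They must also lose neither weights nor derivatives. The main new estimate is Proposition 7. It uses a relativistic version of the change of variables in [1]. As in the nonrelativistic theory, the weight compensates for a singular Jacobian.

We differentiate in momentum only along Lorentz generators, for which $Q$ obeys a Leibniz rule. Such a rule was obtained by Cao and Li [4]. The gauge is Oliynyk's conformal wave gauge [14], and our metric variables are a variant of his. We let the top norm of $f$ grow like $\tau^{-1/2}$, which the Einstein equations tolerate. The passage from a late-time theorem to stability follows Ringström's strategy [15].

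We use without proof the theory of linear wave equations, Sobolev and Moser inequalities, the collision symmetries [5], and the Choquet-Bruhat–Geroch construction [6].

## 2. The collision operator

All constants in this section are independent of $\tau\in(0,1]$. We use the elementary relations
$$\frac{p^0}{2q^0}\le1+\frac{r^2}2=-\eta(p,q)\le2p^0q^0,\qquad s\le4p^0q^0,\qquad \frac{|p-q|}{\sqrt{p^0q^0}}\le r\le|p-q|. \tag{2}$$
The first inequality follows from $q^0-|q|\ge1/(2q^0)$. For the last three, see [8, Lemma 2]. Since $(1+r)\sqrt s\le\frac32s$, condition (K) gives $B\le\frac32\sigma_0(\theta)$.

The measure $B\,d\omega\,dp\,dq$ is invariant under exchanging $(p,q)$ with $(p',q')$, and under exchanging the two particles. Hence
$$\int Q^+(F,G)\Psi\,dp=\iiint B\,F(p)G(q)\Psi(p')\,d\omega\,dp\,dq, \tag{3}$$
and $Q(f,f)$ is orthogonal to $1$ and $p^\mu$. In particular, the Boltzmann equation on any spacetime implies $\operatorname{div}T=0$.

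Put $c=\cos(\theta/2)$ and $c'=\sin(\theta/2)$. The formula for $p'$ gives
$$r(p',q)=c\,r(p,q),\qquad r(p',p)=c'\,r(p,q). \tag{4}$$
If $|q|\le|p|$, conservation of energy gives $p'^0-1\le2(p^0-1)$, and hence
$$p'^0\le2p^0,\qquad |p'|\le2|p|. \tag{5}$$
For fixed $p,q,\theta$, let $\operatorname{Av}_\theta\Phi(p,q)$ be the average of $\Phi(p')$ over the azimuth of $\omega$.

**Lemma 5.** *For $\Phi\ge0$, $0<\theta<\pi$ and every $q$,*
$$\int\operatorname{Av}_\theta\Phi(p,q)\,\frac{dp}{p^0}\le c^{-4}\int\Phi(p)\,\frac{dp}{p^0}.$$

*Proof.* By Lorentz invariance we may take $q$ at rest. Both sides are then integrals of $\Phi$ against rotation-invariant measures. So we may assume that $\Phi$ depends only on $r(\cdot,q)$. Since $p^0=1+r^2/2$, the radial part of $dp/p^0$ is $2\pi r^2\sqrt{4+r^2}\,dr$. By (4), the claim reduces to
$$\int_0^\infty\Phi(cr)\,r^2\sqrt{4+r^2}\,dr\le c^{-4}\int_0^\infty\Phi(r)\,r^2\sqrt{4+r^2}\,dr.$$
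This follows by substitution, because $c\le1$. ∎

**Lemma 6.** *Let $m(p)=\langle p/\tau\rangle$ and $\ell\ge2$. Then*
$$m(p')^\ell\le C_\ell\Big[(q^0)^2c^2\Big(\frac{p'^0}{p^0}\Big)^{1/2}m(p)^\ell+(p^0)^2c'^2\Big(\frac{p'^0}{q^0}\Big)^{1/2}m(q)^\ell\Big].$$

*Proof.* The statement is symmetric under $(p,c)\leftrightarrow(q,c')$.

Suppose first that $m(p')\le2\min\{m(p),m(q)\}$. By symmetry assume $c^2\ge1/2$. By (2) and (4),
$$2p'^0q^0\ge1+\frac{c^2r^2}2\ge\frac{p^0}{4q^0}.$$
Thus $(q^0)^2c^2(p'^0/p^0)^{1/2}\ge1/6$, and the first term suffices.

Otherwise, assume by symmetry that $|q|\le|p|$, so that $m(p')>2m(q)$. Then $|p'|>2|q|$ and $|p'|>\tau$. We have $r^2\le8|p|^2q^0/p^0$: for $|p|\le1$ use $r\le2|p|$, and for $|p|\ge1$ use $r^2\le4p^0q^0$. Therefore
$$|p'|^2\le4|p'-q|^2\le4p'^0q^0c^2r^2\le32\,c^2(q^0)^2\frac{p'^0}{p^0}|p|^2 .$$
Since $m(p')^2\le2|p'|^2/\tau^2$, this gives
$$m(p')^2\le64\,c^2(q^0)^2\frac{p'^0}{p^0}\,m(p)^2.$$
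Finally, (5) gives $m(p')^{\ell-2}\le(2m(p))^{\ell-2}$ and $p'^0/p^0\le(2p'^0/p^0)^{1/2}$. ∎

Write $|F|_\ell=\|\langle v\rangle^\ell F\|_{L^2(dv)}$ and $[F]_\ell=\|\langle v\rangle^\ell F\|_{L^1(dv)}$.

**Proposition 7.** *We have*
$$|Q^\pm(F,G)|_\ell\le C_\ell\,\tau^3\big(|F|_\ell|G|_4+|F|_4|G|_\ell\big)\qquad(\ell\ge2), \tag{6}$$
$$[Q^\pm(F,G)]_\ell\le C_\ell\,\tau^3\big([F]_\ell[G]_0+[F]_0[G]_\ell\big)\qquad(\ell\ge0). \tag{7}$$

*Proof.* We may assume $F,G\ge0$. Since $p^0\le\langle v\rangle$ and $\langle v\rangle^{-2}\in L^2(\mathbb R^3)$,
$$\int(p^0)^2G\,dp\le C\tau^3|G|_4. \tag{8}$$
The bounds for $Q^-$ follow from $Q^-(F,G)\le CF\int G\,dq$. The bound (7) for $Q^+$ follows from (3) and $m(p')\le2\max\{m(p),m(q)\}$.

For (6), apply (3) to the test function $m^\ell\Psi$, where $\Psi\ge0$. Use $B\le\frac32\sigma_0$ and Lemma 6. The first term of that lemma contributes at most a constant times
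$$\int_0^\pi\sigma_0\sin\theta\int(q^0)^2G(q)\Big\{\int m^\ell F(p)\,\frac{c^2}{\sqrt{p^0}}\operatorname{Av}_\theta\Phi(p,q)\,dp\Big\}\,dq\,d\theta,$$
where $\Phi(p)=\sqrt{p^0}\,\Psi(p)$. By Cauchy–Schwarz and Lemma 5 applied to $\Phi^2$, the expression in braces is at most $\|m^\ell F\|_{L^2(dp)}\|\Psi\|_{L^2(dp)}$. The second term is symmetric. Duality and (8) give (6). ∎

Put $\beta^\mu=p^\mu/p^0$. The operators $p^0Q^\pm$ commute with Lorentz transformations, because $r$, $\theta$, $d\omega$ and $dq/q^0$ are invariant. The generators of these transformations are $R_{ij}$ and $\tau^{-1}L_i=p^0\partial_{p^i}$. Differentiate along their flows, which (6) justifies for Schwartz functions. We obtain the ordinary Leibniz rule for $R_{ij}$, and
$$L_iQ^\pm(F,G)=Q^\pm(L_iF,G)+Q^\pm(F,L_iG)-\tau\beta^iQ^\pm(F,G).$$
No derivative of $\sigma$ occurs. Since $L_i\beta^j=\tau(\delta^{ij}-\beta^i\beta^j)$, iteration gives
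$$Z^IQ^\pm(F,G)=\sum_{|J|+|K|\le|I|}c^I_{JK}(\tau,\beta)\,Q^\pm(Z^JF,Z^KG), \tag{9}$$
with polynomial, hence bounded, coefficients.

For Hilbert-space-valued functions on $\Sigma$, the embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$ give
$$\big\|\,|F|\,|G|\,\big\|_{L^2}\le C\|F\|_{H^i}\|G\|_{H^j}\qquad(i,j\ge0\text{ integers},\ i+j\ge2). \tag{10}$$
Combining (6), (9) and (10), we obtain for $\ell\ge4$ and $n\ge4$
$$\begin{aligned}\|Q^\pm(F,G)\|_{3,\ell}&\le C\tau^3\big(\|F\|_{3,\ell}\|G\|_{3,4}+\|F\|_{3,4}\|G\|_{3,\ell}\big),\\ \|Q^\pm(F,G)\|_{n,\ell}&\le C\tau^3\big(\|F\|_{n,\ell}\|G\|_{n-1,\ell}+\|F\|_{n-1,\ell}\|G\|_{n,\ell}\big).\end{aligned} \tag{11}$$

## 3. The equations in conformal variables

Write $\tilde g=\tau^{-2}g$ and $X_0=\partial_\tau$. Let $\nabla$ be the connection of $g$, and $D$ that of $\bar g=-d\tau^2+\gamma$. The metric unknowns are the components $g^{\mu\nu}$ in the frame $X_\mu$. The symbol $X\phi$ denotes all four derivatives $X_\mu\phi$.

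Call $g$ *admissible* if $g^{00}<0$ and $(g^{ij})$ is positive definite. Put $N=(-g^{00})^{-1/2}$. In this section, constants may depend on a bound for $\|g\|_{H^4}+\|\partial_\tau g\|_{H^3}$ and on a compact set of admissible matrices containing the values of $g$. They do not depend on $\tau$.

### 3.1 The Einstein equations

Let $\Gamma^\mu_{\alpha\beta}$ be the difference tensor $\nabla-D$, and $\Gamma^\mu=g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}$. For a given smooth vector field $\zeta$, define
$$y^\mu=\tau^{-1}(g^{0\mu}+\delta_0^\mu),\qquad W^\mu=\Gamma^\mu+2y^\mu-\zeta^\mu .$$
Let $\mathcal G$ and $S$ be the left and right sides of the Einstein equations, with indices raised by $g$. The conformal transformation law gives
$$\mathcal G^{\mu\nu}=R^{\mu\nu}(g)+2\tau^{-1}\nabla^\mu\nabla^\nu\tau-\tau^{-1}g^{\mu\nu}(\Gamma^0+3y^0).$$
The reduced Einstein equations are
$$\mathcal G^{\mu\nu}-\nabla^{(\mu}W^{\nu)}+\tau^{-1}g^{\mu\nu}W^0=S^{\mu\nu}. \tag{12}$$

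Let $\Box=g^{\alpha\beta}X_\alpha X_\beta$ act on components. Then $R^{\mu\nu}-\frac12\Box g^{\mu\nu}-\nabla^{(\mu}\Gamma^{\nu)}$ is a smooth function of $(x,g,Xg)$. Differentiating $\tau y=\nabla\tau+\partial_\tau$ gives
$$\tau\nabla^{(\mu}y^{\nu)}+g^{0(\mu}y^{\nu)}=\nabla^\mu\nabla^\nu\tau-\tfrac12\partial_\tau g^{\mu\nu}.$$
So for $\zeta=0$, with $\mathcal P=\Box+2\tau^{-1}\partial_\tau$, equation (12) becomes
$$\mathcal Pg^{\mu\nu}+\frac2\tau\big(g^{0\mu}y^\nu+g^{0\nu}y^\mu-g^{\mu\nu}y^0\big)=\mathcal F^{\mu\nu}(x,g,Xg)+2S^{\mu\nu}. \tag{13}$$
Here $\mathcal F$ is smooth and has no explicit dependence on $\tau$. A nonzero $\zeta$ adds a smooth function of $(\tau,x,g,Xg)$ for $\tau>0$.

Define the wave energy by
$$E[\phi]^2=\sum_{|I|\le3}\int_\Sigma|\partial_\tau X^I\phi|^2+N^2g^{ij}\,X_iX^I\phi\cdot X_jX^I\phi\;dx .$$
It is equivalent to $\|X\phi\|_{H^3}^2$, and $\|\partial_\tau\phi\|_{H^3}\le E[\phi]$ with constant one. For $\kappa\ge0$,
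$$-\frac d{d\tau}E[\phi]\le CE[\phi]+\big\|N^2\Box\phi+\kappa\tau^{-1}\partial_\tau\phi\big\|_{H^3}. \tag{14}$$
This is the usual energy inequality for $N^2\Box=-\partial_\tau^2+2N^2g^{0i}X_i\partial_\tau+N^2g^{ij}X_iX_j$. The additional term commutes with $X^I$. It contributes $-2\kappa\tau^{-1}\|\partial_\tau\phi\|_{H^3}^2\le0$ to $-\frac d{d\tau}E^2$.

### 3.2 The Boltzmann equation

Let $e_0=N\nabla\tau$ be the future unit normal for $g$. Obtain $e_i$ from $X_i$ by Gram–Schmidt, and put $\Omega_{\mu\nu i}=g(\nabla_{e_\mu}e_\nu,e_i)$. Then
$$\Omega_{\mu0i}=N\,\nabla^2\tau(e_\mu,e_i),\qquad \Omega_{00i}=e_i(\log N). \tag{15}$$
Since $D\,d\tau=0$, the Hessian $\nabla^2\tau$ is linear in $Dg$.

Momenta are measured in the $\tilde g$-orthonormal frame $\tau e_\mu$. The tangent of a causal $\tilde g$-geodesic is then $\tau^2V$, where $V=v^\mu e_\mu$ and $v^\mu=p^\mu/\tau$. The geodesic equation reads $\nabla_VV=-\tau^{-1}g(V,V)\nabla\tau$. The right side is normal to the slices, so
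$$V(v^i)=-v^\mu v^\nu\Omega_{\mu\nu i},\qquad V(\tau)=-v^0/N. \tag{16}$$
In the variables $(\tau,x,v)$, the Boltzmann equation is therefore
$$(-\partial_\tau+\mathcal A)f=\tau^{-1}N\,Q(f,f), \tag{17}$$
where
$$\mathcal A=N^2g^{0i}X_i+N\beta^ie_i-\tau^{-1}N\beta^\mu\Omega_{\mu0i}L_i-\tfrac12N\beta^\mu\Omega_{\mu ij}R_{ij}.$$
This operator has the form $\sum_Za_{Z,\mu}(\tau,x)\beta^\mu Z$. Put $\|\mathcal A\|_n=\sum\|a_{Z,\mu}\|_{H^n}$.

The components of $S$ are linear combinations of the moments $\tau\int f\beta^\mu\beta^\nu p^0\,dv$, with coefficients smooth in $g$. Together with (15), this gives
$$\|\mathcal A\|_3\le C\big(1+\tau^{-1}\|Dg\|_{H^3}\big),\qquad \|S\|_{H^3}\le C\tau\|f\|_{3,4}. \tag{18}$$

**Lemma 8.** *For $n=0$ and $n=3$,*
$$-\frac d{d\tau}\|F\|_{n,\ell}\le C(1+\|\mathcal A\|_3)\|F\|_{n,\ell}+\|(-\partial_\tau+\mathcal A)F\|_{n,\ell}.$$
*For $n\ge4$ the same holds with the first term on the right replaced by*
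$$C(1+\|\mathcal A\|_{n-1})\|F\|_{n,\ell}+C\|\mathcal A\|_n\|F\|_{n-1,\ell}.$$

*Proof.* Each $Z$ has bounded divergence with respect to $dv\,dx$. Also $|Z\langle v\rangle|\le\langle v\rangle$ and $|Z\beta|\le C$. Integration by parts gives
$$\Big|\iint\langle v\rangle^{2\ell}G\,\mathcal AG\,dv\,dx\Big|\le C\|\mathcal A\|_3\|G\|_{0,\ell}^2.$$
We apply this to $G=Z^IF$. It remains to control two commutators.

We have $[L_i,L_j]=\tau^2R_{ij}$. All other commutators of the $Z$'s are combinations of $Z$'s with smooth coefficients depending only on $x$. Hence $[Z^I,\mathcal A]F$ is a sum of bounded functions times
$$X^Ja_{Z,\mu}\;Z^KF,\qquad |J|,|K|\le|I|,\quad |J|+|K|\le|I|+1 .$$
By (10), these terms obey the stated bounds.

At fixed $v$ we have $[\partial_\tau,L_i]=\tau^{-1}b\,L_i$, where $b=|p|^2/(p^0)^2\ge0$. The other fields commute with $\partial_\tau$. If $Z^I$ contains $j$ factors $L$, then
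$$[\partial_\tau,Z^I]=j\,\tau^{-1}b\,Z^I+\sum_{|K|<|I|}O(1)\,Z^K. \tag{19}$$
Indeed, $X_i$ and $R_{ij}$ annihilate $b$, and each $L_i$ falling on $b$ produces a factor $\tau$. The first term of (19) makes a nonpositive contribution to $-\frac d{d\tau}\|F\|^2_{n,\ell}$, and we discard it. ∎

## 4. The Cauchy problem

Put $\mathcal N_{n,\ell}(g,f)=\|g\|_{H^{n+1}}+\|\partial_\tau g\|_{H^n}+\|f\|_{n,\ell}$. In this section, constants may depend on a positive lower bound for $\tau$.

**Proposition 9.** *Prescribe $(g,\partial_\tau g,f)$ at $\tau_0$, with $g$ admissible. Then (12), (17) have a unique solution on some interval $(\tau_*,\tau_0]$, and $f\ge0$. If $\tau_*>0$, the solution extends past $\tau_*$ provided that $\mathcal N_{3,4}$ stays bounded and $g$ stays in a compact set of admissible matrices. Uniqueness also holds locally in space.*

*Proof.* We iterate. Start with a metric affine in $\tau$ and a distribution constant in $\tau$, both matching the data. Given $(g_j,f_j)$, obtain $g_{j+1}$ from (12), with the coefficients and lower-order terms evaluated at $(g_j,f_j)$. Obtain $f_{j+1}$ from
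$$(-\partial_\tau+\mathcal A_j)f_{j+1}=\tau^{-1}N_j\big(Q^+(f_j,f_j)-Q^-(f_{j+1},f_j)\big).$$
The gain term is nonnegative, and it is Schwartz by (11). The loss term is $f_{j+1}$ times a smooth function whose $Z$-derivatives are all bounded, by the argument for (9). The characteristic flow changes $\langle v\rangle$ by a bounded factor and has polynomially bounded derivatives. So $f_{j+1}$ is nonnegative and Schwartz.

Apply (11), (14), (18) and Lemma 8. By induction, $\mathcal N_{3,4}(g_j,f_j)$ is uniformly bounded and $g_j$ is uniformly admissible on a short interval. The length of this interval depends on the data only through their $\mathcal N_{3,4}$ norm and admissibility bounds.

On the same interval, the higher-order versions of these estimates give
$$\mathcal N_{n,\ell}(g_{j+1},f_{j+1})(\tau)\le C+C\int_\tau^{\tau_0}\big(\mathcal N_{n,\ell}(g_j,f_j)+\mathcal N_{n,\ell}(g_{j+1},f_{j+1})\big).$$
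Apart from the data, $C$ depends only on the bound for $\mathcal N_{3,4}$ if $n=3$, and on the bound for $\mathcal N_{n-1,\ell}$ if $n\ge4$. Hence every norm is bounded uniformly in $j$.

Let $d_j=\mathcal N_{0,4}(g_j-g_{j-1},f_j-f_{j-1})$. We have
$$\|(\mathcal A_j-\mathcal A_{j-1})f_j\|_{0,4}\le Cd_j\sum_Z\sup_x|Zf_j|_4\le Cd_j.$$
Differences of collision terms are controlled by (6), placing the factor that is not a difference in $L^\infty_x$. The $L^2$ energy estimates then give
$$d_{j+1}(\tau)\le C\int_\tau^{\tau_0}(d_j+d_{j+1}).$$
Thus the iterates converge. By interpolation they converge in every norm, and the limit is a solution.

The same difference estimate proves uniqueness. It localizes to truncated cones, because $Q$ is local in $x$ and all characteristic speeds are bounded. The continuation criterion follows from the dependence of the existence time on the data. ∎

**Proof of Theorem 1.** Suppose first that $\Sigma$ is closed and oriented. Given $(h,k,f_0)$, prescribe at $\tau_0$
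$$g=-d\tau^2+\tau_0^2h,\qquad \partial_\tau g_{ij}=2\tau_0(h-k)_{ij},\qquad f=f_0. \tag{20}$$
These induce the given data. On this slice $y=0$, and
$$\Gamma^0=-\tfrac12\partial_\tau g^{00}-\tfrac12g_{ij}\partial_\tau g^{ij},\qquad \Gamma^i=-\partial_\tau g^{0i}-D_jg^{ij}+\tfrac12g^{ij}g_{ab}D_jg^{ab}. \tag{21}$$
So there is a unique choice of $\partial_\tau g^{0\mu}$ for which $W=0$ initially.

Solve the reduced system. The constraints and (12) give $\partial_\tau W=0$ initially. Since $\operatorname{div}T=0$, the Bianchi identity turns (12) into a homogeneous linear wave system for $W$. Hence $W=0$, and we have a solution of the Einstein–Boltzmann system.

For a general $\Sigma$, transplant the data on a small ball into a torus and extend them arbitrarily, keeping $h$ Riemannian and $f_0\ge0$. The same argument applies in the domain of dependence of the ball.

In any given development, $W=0$ is a semilinear wave system for the map $(\tau,x)$. Solve it with initial conditions $\tau=\tau_0$, $x=\mathrm{id}$, $n(\tau)=-\tau_0$ and $n(x)=0$. This puts the development in our gauge near any point of $\Sigma$, with reduced data (20). By Proposition 9, any two developments are therefore isometric near $\Sigma$, and the isometry preserves $f$.

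We now have local existence and local geometric uniqueness from every spacelike hypersurface. These are the inputs to the gluing construction of Choquet-Bruhat and Geroch ([6]; see [15] for kinetic matter), which yields the maximal future development. ∎

**Lemma 10 (Cauchy stability).** *Let $(-dt^2+h(t),f_*)$ be a solution on $[0,t_1]\times\Sigma$. Consider data at a sufficiently small distance $d$ from its data at $t=0$. Their development contains a Cauchy surface whose data are within distance $Cd$ of those at $t=t_1$.*

*Proof.* Put $\tau=e^{-t}$ and $g_*=-d\tau^2+\tau^2h(t)$. Choose $\zeta^\mu=\Gamma^\mu[g_*]$, so that $(g_*,f_*)$ solves the reduced system. Solve the same system for the perturbed data, and let $\Delta=\mathcal N_{3,4}(g-g_*,f-f_*)$. By (20) and (21), $\Delta(1)\le Cd$.

Subtract the equations. The background is smooth and Schwartz, so $(\mathcal A-\mathcal A_*)f_*$ and $(N^2\Box-N_*^2\Box_*)g_*$ are $O(\Delta)$ in $\|\cdot\|_{3,4}$ and $H^3$ respectively. While $\Delta$ is small, (11), (14) and Lemma 8 give
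$$\Delta(\tau)\le Cd+C\int_\tau^1\Delta.$$
Gronwall's inequality and the continuation criterion give existence on $[e^{-t_1},1]$, with $\Delta\le Cd$. ∎

## 5. Proof of Theorem 2

Take $\zeta=0$ and the reduced data (20), (21).

### Step 1. The singular terms

Define
$$w^{ij}=-g^{00}g^{ij}-\gamma^{ij},\qquad U=(w,Xw,y,\tau Xy).$$
Recall that $g^{0\mu}=-\delta_0^\mu+\tau y^\mu$. Thus $g$ and $Xg$ are smooth functions of $(\tau,x,U)$ for $\tau\in[0,1]$ and $|U|$ small. At $U=0$ we have $g=\bar g$ and $Dg=0$.

Write $\simeq$ for equality modulo *regular terms*. By these we mean smooth functions of $(\tau,x,U)$ on this set, and such functions times components of $S$. The components of (13) give
$$\mathcal Pg^{0\mu}\simeq-2\tau^{-1}g^{00}y^\mu,\qquad \mathcal Pg^{ij}\simeq2\tau^{-1}g^{ij}y^0 .$$
Direct differentiation gives
$$\mathcal P(\tau y^\mu)+2\tau^{-1}g^{00}y^\mu=\tau\Box y^\mu+2y^\alpha\,\tau X_\alpha y^\mu+2y^0y^\mu.$$
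Hence $\tau\Box y\simeq0$. In the equation for $w$ the two singular terms cancel:
$$\mathcal Pw^{ij}\simeq-g^{00}\,\mathcal Pg^{ij}-g^{ij}\,\mathcal Pg^{00}\simeq0 .$$
Finally, $(N^2-1)/\tau=N^2y^0$ is regular. We conclude that
$$N^2\Box w+2\tau^{-1}\partial_\tau w\simeq0,\qquad \tau N^2\Box y\simeq0. \tag{22}$$

### Step 2. Global existence

By (20) and (21), $\|U(\tau_0)\|_{H^3}\le C\varepsilon$. Assume on $(\tau_*,\tau_0]$ that
$$\|U\|_{H^3}\le\delta,\qquad \tau^2\|f\|_{3,4}\le1. \tag{23}$$
For $\delta$ small, $g$ is uniformly admissible and $\|g-\bar g\|_{H^4}+\|Dg\|_{H^3}\le C\|U\|_{H^3}$. The constants below are independent of $\delta$, $\tau_0$ and $M$.

By Lemma 8, (11) and (18),
$$-\frac d{d\tau}\|f\|_{3,4}\le C_1\Big(1+\frac\delta\tau+\tau^2\|f\|_{3,4}\Big)\|f\|_{3,4}.$$
Fix $\delta$ so that $C_1\delta\le1/2$. Then
$$\|f(\tau)\|_{3,4}\le CM(\tau_0/\tau)^{1/2}. \tag{24}$$

For the metric, use the energy
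$$\mathcal E=\|w\|_{H^3}+E[w]+\|y\|_{H^3}+\tau E[y],$$
which is equivalent to $\|U\|_{H^3}$. By (18), regular terms have $H^3$ norm at most $C(1+\tau\|f\|_{3,4})$. Hence (14) and (22) give
$$\begin{aligned}-\tfrac d{d\tau}\big(\|w\|_{H^3}+E[w]\big)&\le C(1+\tau\|f\|_{3,4}),\\ -\tfrac d{d\tau}\big(\tau E[y]\big)&\le-E[y]+C(1+\tau\|f\|_{3,4}),\\ -\tfrac d{d\tau}\|y\|_{H^3}&\le E[y].\end{aligned}$$
The terms $\pm E[y]$ cancel in the sum. Integrating and using (24), we find
$$\mathcal E(\tau)\le\mathcal E(\tau_0)+C\tau_0+C\tau_0^2M\le C\varepsilon .$$
Also $\tau^2\|f\|_{3,4}\le C\varepsilon$ by (24). For $\varepsilon_0$ small, both bounds in (23) are strictly improved. By continuity and Proposition 9, the solution exists on $(0,\tau_0]$. It satisfies (24) and $\|U\|_{H^3}\le C\varepsilon$ there.

### Step 3. Completeness

The coefficients $\Omega$ are bounded in $H^3$. Since $N^{-2}=1-\tau y^0$, formula (15) gives the improved bound
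$$\|\Omega_{00i}\|_{H^2}=\big\|\tfrac12\tau N^2e_i(y^0)\big\|_{H^2}\le C\tau. \tag{25}$$
Consider a null or unit timelike geodesic, with affine parameter $\lambda$. Then $|v|\le v^0\le\tau^{-1}+|v|$. By (16) and (25),
$$|dv/d\tau|\le C(\tau v^0+|v|)\le C(1+|v|).$$
So $v$ stays bounded, and the geodesic continues until $\tau\to0$. Moreover $|d\tau/d\lambda|=\tau^2v^0/N\le C\tau$, with $C$ depending on the geodesic. Thus $\lambda\to\infty$.

The slices are Cauchy surfaces, because $\Sigma$ is compact and causal curves have bounded speed in $\tau$. The development is maximal, since in a proper extension some timelike geodesic would leave it in finite proper time. This proves (a).

### Step 4. Asymptotics

The bound on $U$ gives $|Xg|+|X_iXg|\le C$ and $g^{0\mu}+\delta_0^\mu=O(\tau)$. Hence $g$ has the stated Lipschitz extension, and the $H^4$ bound passes to the limit. Equation (13) gives $|\partial_\tau^2g|\le C/\tau$.

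The rescaled metric in (b) has components $\tau^{-2}g_{\mu\nu}(\lambda\tau,\lambda x)$. By these bounds it differs from the de Sitter metric by $O(\lambda)$ in $C^2_{\rm loc}$. This proves (b).

For (c), write the only singular part of $\mathcal A$ as
$$\tau^{-1}N\beta^\mu\Omega_{\mu0i}L_i=N\Big(\tau^{-1}\Omega_{00i}+\frac{v^j}{p^0}\,\Omega_{j0i}\Big)L_i .$$
By (25), it is bounded uniformly in $\tau$ at the cost of one derivative and one power of $\langle v\rangle$. Therefore
$$\|\partial_\tau f\|_*\le C\|f\|_{3,4}+C\tau^2\|f\|_{3,4}^2\le CM(\tau_0/\tau)^{1/2}.$$
Integration gives $f_\infty$ and the stated rate.

Finally, $\tau^{-3}T^{\mu\nu}=\int f\beta^\mu\beta^\nu p^0\,dv$. Its convergence follows from
$$|\beta^\mu\beta^\nu p^0-\delta^\mu_0\delta^\nu_0|\le\tau|v|,\qquad \sup_x\int\langle v\rangle|F|\,dv\le C\|F\|_* .\qquad∎$$

## 6. Proof of Theorem 3

We show that the unperturbed solution exists globally and eventually satisfies (1).

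By Theorem 1, left translations and deck transformations extend to the development of the lifted data. The normal exponential map therefore gives a left-invariant solution $(-dt^2+h(t),f)$ on $[0,t_+)\times G$, and this solution descends to $\Sigma$. Take $t_+$ maximal. The constants below depend on the data but not on $t$.

### Step 1. The geometry

This step follows Wald [17]. Write $K=h^{-1}k=H\,\mathrm{Id}+A$ with $A$ trace free. Let $\Pi$ be the spatial stress. Since $f\ge0$, we have $\Pi\ge0$ and $\operatorname{tr}\Pi\le\rho$. Define $a$ by $\dot a=Ha$ and $a(0)=1$. The Einstein equations give
$$6(H^2-1)=|A|^2+2\rho-R_h,\qquad \dot H\le1-H^2,\qquad \dot A=-3HA+(\Pi-\operatorname{Ric}_h)^{\rm tf}, \tag{26}$$
where the last equation is for endomorphisms and tf denotes the trace-free part.

The metric $a^{-2}h(t)$ has the same volume form as $h(0)$, so (W) gives $R_h\le R_0a^{-2}$. While $H>0$ we have $a\ge1$, and hence $H\ge c_0:=\sqrt{1-R_0/6}>0$. By continuity this bound holds throughout.

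By (26), $a^2(H^2-1)$ is nonincreasing and bounded below by $-R_0/6$. Therefore
$$|H-1|+|A|^2+\rho\le Ca^{-2}.$$
Since $a\ge e^{c_0t}$, the function $H-1$ is integrable. So $a$ is comparable to $e^t$, and $|K-\mathrm{Id}|\le Ce^{-t}$.

The metric $\gamma(t)=e^{-2t}h(t)$ satisfies $\dot\gamma=2\gamma\big((K-\mathrm{Id})\,\cdot,\cdot\big)$. It thus stays in a compact set of left-invariant metrics, and $|\operatorname{Ric}_h|_h\le Ce^{-2t}$. The last equation in (26) now gives $\frac d{dt}(a^3|A|)\le Ce^t$. Consequently
$$|K-\mathrm{Id}|\le Ce^{-2t}. \tag{27}$$

### Step 2. The distribution function

Put $\tau=e^{-t}$, so that $g=-d\tau^2+\gamma(t)$ and $N=1$. Write (17) on $G$, using a left-invariant frame in place of $X_i$. Then $f$ is independent of $x$.

By (27), $\partial_\tau\gamma=O(\tau)$. Hence $\Omega_{\mu0i}=O(\tau)$ and $\Omega_{\mu ij}=O(1)$. So $\mathcal A$ acts on $f$ as a combination of $\beta^\mu L_i$ and $\beta^\mu R_{ij}$, with uniformly bounded coefficients depending only on $\tau$.

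Let $M_{n,\ell}=\sum_{|I|\le n}[Z^If]_\ell$. Since $f\ge0$ and $\int Q(f,f)\,dv=0$, integrating (17) gives
$$-\tfrac d{d\tau}M_{0,0}\le CM_{0,0}.$$
Next, commute (17) with $Z^I$, multiply by $\langle v\rangle^\ell\operatorname{sgn}(Z^If)$, and integrate. The singular term in (19) again has the good sign. By (7) and (9),
$$-\tfrac d{d\tau}M_{0,\ell}\le C(1+M_{0,0})M_{0,\ell},$$
$$-\tfrac d{d\tau}M_{n,\ell}\le C(1+M_{0,\ell})M_{n,\ell}+CM_{n-1,\ell}^2\qquad(n\ge1).$$
Each inequality is linear in its highest norm, and the $\tau$-interval has length at most one. By induction, every $M_{n,\ell}$ is bounded, whatever the size of the data.

We have $\partial_{v^i}=(p^0)^{-1}L_i$, and all $v$-derivatives of $(p^0)^{-1}$ are uniformly bounded. By Sobolev embedding, $f(\tau,\cdot)$ is therefore bounded in the Schwartz space $\mathcal S(\mathbb R^3_v)$.

### Step 3. Conclusion

Suppose $t_+<\infty$. By these bounds and the evolution equations, $(h,k,f)$ converges as $t\to t_+$ to an initial data set of Bianchi type. Restart from this limit. The two solutions join smoothly, since the equations determine all time derivatives. This contradicts maximality, so $t_+=\infty$.

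By (27), $\gamma(t)$ converges to a smooth metric $\gamma$ on $\Sigma$, and
$$\|\tau^2h(t)-\gamma\|_{H^4}+\tau\|k(t)-h(t)\|_{H^3}\le C\tau .$$
On a compact fundamental domain, the frame $e_i$ built from $X_i$ differs from the left-invariant orthonormal frame by a rotation. This rotation depends smoothly on $x$ and $\gamma(t)$, so its $x$-derivatives are uniformly bounded. Step 2 therefore gives $\|f(t)\|_{3,4;\tau}\le C$.

Thus the quantity $\varepsilon$ in (1), for the data at time $t_1$ and with $\tau_0=e^{-t_1}$, is $O(e^{-t_1})$. Fix $t_1$ so that it is less than $\varepsilon_0/2$. For fixed $\tau_0$, the quantity $\varepsilon$ is continuous with respect to the distance $d$. By Lemma 10, the development of any sufficiently close data set contains a Cauchy surface satisfying (1).

Theorem 2 describes the future of this surface. Every future-inextendible causal geodesic enters that region, and so is future complete. ∎

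## 7. Proof of Corollary 4

Every closed 3-manifold has a metric $\gamma$ of constant scalar curvature [2]. Set
$$h=\tau_0^{-2}\gamma,\qquad f_0=\varphi(p/\tau_0),\qquad k=Hh,\qquad H=\big(1+\tfrac13\rho-\tfrac16\tau_0^2R_\gamma\big)^{1/2}.$$
The density $\rho=O(\tau_0^3)$ is constant, and the current vanishes because $\varphi$ is even. Hence the constraints hold.

As $\tau_0\to0$ we have $H-1=O(\tau_0^2)$ and $M=O(1)$, so $\varepsilon=O(\tau_0)$. For small $\tau_0$, Theorem 2 therefore applies to all data in a neighbourhood of this data set, with $M$ bounded independently of $\tau_0$. Part (c), evaluated at $\tau=\tau_0$, gives $\|f_\infty-f(\tau_0)\|_*\le C\tau_0$ on that neighbourhood. Choose $\tau_0$ so that $C\tau_0<\delta/2$. Then shrink the neighbourhood so that $\|f(\tau_0)-\varphi\|_*<\delta/2$. ∎
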